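\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\La}{\Lambda}
\newcommand{\cbar}{\widehat{\mathbb C}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fG}{\mathfrak G}
\newcommand{\Xcc}{\mathfrak X_{\mathrm{cc}}}
\DeclareMathOperator{\wt}{wt}

\title[Stretch factors and quasisymmetric universality]{Stretch factors, quasisymmetric universality and topological rigidity of Kleinian and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which limit sets of convex cocompact Kleinian groups are quasisymmetrically universal: they are the sphere and the carpet-free limit sets whose rigid pieces are pairwise disjoint. The last condition is necessary. This disproves the characterization stated by Ha\"issinsky and Luo, and a conjecture of Luo, Mj and Mukherjee. The same criterion holds, without planarity, for hyperbolic groups of conformal dimension one. We classify both families of groups up to quasi-isometry, using a topological rigidity theorem for their rigid vertex groups.
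\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks when the topology of a limit set determines its geometry. The geometry in question is the one preserved by \emph{quasisymmetric} homeomorphisms, those for which $d(hx,hy)/d(hx,hz)\le\eta\big(d(x,y)/d(x,z)\big)$ for some homeomorphism $\eta$ of $[0,\infty)$. Two hyperbolic groups are quasi-isometric exactly when their boundaries are quasisymmetric \cite{Pau96}, so this is also a question about groups.

Quasi-Fuchsian limit sets are all quasisymmetric to one another, whereas round Sierpi\'nski carpets are rigid \cite{BKM09}. Ha\"issinsky and Luo \cite{HL26} recently stated that, for convex cocompact Kleinian groups, embedded carpets are the only reason why homeomorphic limit sets can fail to be quasisymmetric. We show that there is a second reason, and that there is no third. We refer to the four main theorems of \cite{HL26}, in order, as its Theorems A--D.

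\subsection{Quasisymmetric universality}
Let $\Xcc$ be the collection of limit sets of non-elementary convex cocompact Kleinian groups. A homeomorphism between two of them is \emph{ambient} if it extends to a homeomorphism of $\cbar$. Ambient and quasiconformal maps are allowed to reverse orientation. As in \cite{HL26}, $\La\in\Xcc$ is \emph{quasisymmetrically universal} if every member of $\Xcc$ homeomorphic to $\La$ is quasisymmetric to it. It is \emph{quasiconformally universal} if every member ambiently homeomorphic to $\La$ is its image under a quasiconformal map of $\cbar$. A space is \emph{carpet-free} if the Sierpi\'nski carpet does not embed in it.

Let $X$ be a component of the boundary of a hyperbolic group. A \emph{rigid piece} is a maximal subset of $X$, with at least three points, that is not separated by any pair of points of $X$. For Kleinian groups, the rigid pieces are the limit sets of the acylindrical pieces of the JSJ decomposition. Two distinct rigid pieces are disjoint or meet in a cut pair of $X$.

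\begin{thmx}\label{thm:A}
For $\La\in\Xcc$, the following are equivalent.
\begin{enumerate}
\item $\La$ is quasisymmetrically universal.
\item $\La$ is quasiconformally universal.
\item Either $\La=\cbar$, or $\La$ is carpet-free and its rigid pieces are pairwise disjoint.
\end{enumerate}
If these fail, then the limit sets in $\Xcc$ ambiently homeomorphic to $\La$ fall into infinitely many quasisymmetry classes.
\end{thmx}

In \cite[Theorem A]{HL26} the condition on rigid pieces is absent. The following example shows that it is needed. Its proof, in \S\ref{ss:example}, is short and does not use our other theorems.

\begin{theorem}\label{thm:example}
There are convex cocompact Kleinian groups $G_1,G_2,\dots$ whose limit sets are connected, carpet-free, of conformal dimension one and pairwise ambiently homeomorphic, but pairwise not quasisymmetric.
\end{theorem}

Hence Theorems A, B and C of \cite{HL26} are false as stated. So is \cite[Conjecture 1.14]{LMM26}, which predicts universality for limit sets of hyperbolic conformal dynamical systems of conformal dimension one.

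The gap in \cite{HL26} is in the proof of its Theorem 8.3. The construction there needs maps that are close to translations on the cyclic vertex groups, and at a rigid vertex this is inferred from virtual equivariance. But a virtual isomorphism may send the $m$-th power of a generator to a generator. The resulting invariant is the \emph{stretch factor} of Cashen and Martin \cite{CM17}, who used it to distinguish hyperbolic groups with homeomorphic boundaries. We show that it can be varied among Kleinian groups whenever it is defined.

\subsection*{Beyond planar boundaries}
A limit set in $\Xcc$ is carpet-free exactly when its conformal dimension is at most one (see \cite{CM22}). In this form the criterion does not need planarity.

\begin{thmx}\label{thm:B}
Let $G$ be a non-elementary, virtually torsion-free hyperbolic group whose boundary has conformal dimension at most one. The following are equivalent.
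\begin{enumerate}
\item Every hyperbolic group with boundary homeomorphic to $\partial G$ is quasi-isometric to $G$.
\item The rigid pieces of $\partial G$ are pairwise disjoint.
\end{enumerate}
If these fail, then the hyperbolic groups with boundary homeomorphic to $\partial G$ fall into infinitely many quasi-isometry classes.
\end{thmx}

\subsection{Quasi-isometric classification}
Let $\fG$ consist of the groups in Theorem~\ref{thm:B} together with the non-elementary convex cocompact Kleinian groups with $\La\ne\cbar$. Boundaries carry visual metrics, and limit sets carry the spherical metric.

Let $G,G'\in\fG$, and let $h:\partial G\to\partial G'$ be a homeomorphism that is quasisymmetric on every embedded carpet. Suppose that a point $p$ lies in more than one rigid piece. We show in \S\ref{ss:exponents} that each rigid piece $P\ni p$ has an \emph{exponent} $\alpha(h,P,p)>0$, with
\[
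d(hx,hp)\asymp d(x,p)^{\alpha(h,P,p)}\qquad(x\in P).
\]
We call $h$ \emph{balanced} if it is quasisymmetric on every embedded carpet and, at each such $p$, the exponent does not depend on $P$.

\begin{thmx}\label{thm:C}
Two groups $G,G'\in\fG$ are quasi-isometric if and only if there is a balanced homeomorphism $\partial G\to\partial G'$. If both are Kleinian, their limit sets are quasiconformally equivalent in $\cbar$ if and only if there is a balanced ambient homeomorphism between them.
\end{thmx}

Cashen and Martin \cite{CM17} reduce the quasi-isometric classification of one-ended hyperbolic groups to a relative problem on the vertex groups, provided that the rigid vertex groups are quasi-isometrically rigid relative to their edge groups. They leave open whether this always holds. The next theorem proves it for $\fG$, and shows that for carpet-free boundaries the relative problem is purely topological.

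\subsection{Topological rigidity}

\begin{thmx}\label{thm:D}
Let $G\in\fG$, let $P$ be a rigid piece of a component $X$ of $\partial G$, and let $\cL$ be the family of cut pairs of $X$ contained in $P$. The homeomorphisms of $P$ that preserve $\cL$ and are quasisymmetric on every embedded carpet form a uniformly quasi-M\"obius group.
\end{thmx}

This was known when the stabilizer of $P$ is a surface group \cite[Lemma 21]{KK00} or a free group \cite{CM11}. For Kleinian groups it corresponds to \cite[Theorems D and 6.1]{HL26}, which Theorem~\ref{thm:example} does not affect. The proof given there relies on planarity. Ours does not, and it does not use those theorems.

We do not treat groups with parabolic elements. Theorem~\ref{thm:example} shows that the geometrically finite statement \cite[Theorem B]{HL26} also needs an extra condition, but we leave its correct form open.

\subsection{Structure of the paper and outline of the proofs}
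Section~\ref{s:prelim} collects the decompositions we use. In \S\ref{s:obstructions} we modify a group without changing the topology of its boundary, in two ways: by unwrapping one side of a cyclic splitting, and by Dehn surgery inside a carpet piece.

Theorem~\ref{thm:D} is proved in \S\ref{s:rigidity}. As in \cite{HL26}, the induction alternates between free and JSJ decompositions. We look for finite subsets of $P$ whose orbit under the homeomorphism group consists of finitely many orbits of the stabilizer of $P$, and we show that all these sets stay at bounded distance from each other along their orbits.

Section~\ref{s:surfaces} shows that surface pieces can absorb any prescribed stretching along their boundary. In \S\ref{s:universality} we assemble quasi-isometries and quasiconformal maps, and deduce Theorems~\ref{thm:A}--\ref{thm:C}.

\section{Boundaries and decompositions}\label{s:prelim}

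All our statements are unchanged on passing to subgroups of finite index, so we take the groups in $\fG$ to be torsion-free. We write $G_x$ for a stabilizer and $\La(K)$ for a limit set. An action is \emph{cofinite} if it has finitely many orbits. A family of sets is \emph{null} if, for each $\delta>0$, only finitely many members have diameter greater than $\delta$. A \emph{line} is the pair of fixed points of a nontrivial element.

For quasiconvex subgroups, $\La(K)\cap\La(K')=\La(K\cap K')$. So a line that meets $\La(K)$ lies in it, and distinct lines are disjoint. We also use the following fact.
\begin{itemize}
\item[(N)] Let $K\le K'$ be quasiconvex, and let $E$ be a closed $K$-invariant set with $E\cap\La(K')\subset\La(K)$. Then the $K'$-translates of $E$ form a null family.
\end{itemize}
Indeed, the inverses of shortest representatives of $K'/K$ accumulate only on $\La(K')\setminus\La(K)$, which misses $E$, and the convergence property applies.

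\subsection{Free and JSJ decompositions}\label{ss:jsj}
A torsion-free hyperbolic group acts cofinitely on a \emph{Grushko tree}, with trivial edge groups and trivial or one-ended vertex groups. The nontrivial components of the boundary are the limit sets of the one-ended vertex groups. The other components are the ends of the tree. Each edge splits the boundary into two clopen sets, and the edges along a ray give a neighborhood basis of its end.

Let $G$ be one-ended. Then $\partial G$ is locally connected \cite{Swa96}. We call $G$ and $\partial G$ \emph{terminal} if $\partial G$ is a circle or has no cut pair. Otherwise $G$ acts cofinitely, with infinite cyclic edge groups, on Bowditch's \emph{JSJ tree} \cite{Bow98}. Homeomorphisms between boundaries induce isomorphisms of these trees, compatible with the sets $\La_v=\La(G_v)$. There are three kinds of vertices, and each edge has exactly one endpoint of the first kind.
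\begin{itemize}
\item A \emph{cyclic} vertex $w$. The set $\La_w$ is a line. The edges at $w$ are finite in number, at least two, and correspond to the components of $\partial G\setminus\La_w$.
\item A \emph{hanging} vertex $u$. Here $G_u=\pi_1S$ for a compact hyperbolic surface $S$ with geodesic boundary, and the edges at $u$ correspond to the components of $\partial\widetilde S$. Homeomorphisms preserve the cyclic order of $\La_u$ up to reversal.
\item A \emph{rigid} vertex $u$. The sets $\La_u$ are exactly the rigid pieces. The cut pairs contained in $\La_u$ are the lines of the edges at $u$.
\end{itemize}
Let $u$ be hanging or rigid, and let $l$ be the line of an edge at $u$. The \emph{branch} $B_l$ is the closure of the union of the sets $\La_v$ lying beyond that edge. The branches at $u$ are pairwise disjoint, form a null family, and cover $\partial G\setminus\La_u$. Moreover $B_l\cap\La_u=l$, and $B_l\setminus l$ is open.

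If $G$ is Kleinian, the JSJ tree is dual to a family of essential annuli in its Kleinian manifold. The three kinds of vertices correspond to solid tori, $I$-bundles and pared acylindrical pieces; see \cite[\S3.3]{HL26} and the references there.

\subsection{Hierarchies}
The \emph{children} of $G$ are the rigid vertex groups in the JSJ trees of its one-ended free factors. If $G\in\fG$, so are its children, and the following hold.
\begin{itemize}
\item[(H1)] Chains of successive children have bounded length \cite[Corollary 2.7]{LT17}. A terminal group met along such a chain is a closed surface group or, only if $G$ is Kleinian, has a carpet as its limit set \cite[Corollary 1.3]{Mac10}, \cite{Why58}. Since a carpet has no cut pair, every embedded carpet lies in one of these \emph{terminal carpets}.
\item[(H2)] Finitely generated subgroups of $G$ are quasiconvex. This is due to Thurston in the Kleinian case \cite{Mor84}, and follows from (H1) and \cite[Theorem D]{BW13} otherwise. Quasiconvex subgroups are separable, and $G$ is residually finite \cite{Wis21}.
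\item[(H3)] The group $K$ of a terminal carpet is quasiconformally conjugate to a group whose convex core has geodesic boundary \cite{Mor84}. The limit set of the latter is a round carpet of zero area. Quasisymmetric maps between such carpets are M\"obius \cite[Theorem 1.1]{BKM09}. The M\"obius symmetries of a round carpet form a discrete group, so $K$ has finite index in the group of quasisymmetries of $\La(K)$.
\end{itemize}
We use two combination theorems. An acylindrical finite graph of hyperbolic groups with quasiconvex edge groups is hyperbolic, and its vertex groups are quasiconvex \cite{BF92,Kap01}. A compact orientable irreducible $3$-manifold with nonempty boundary and non-elementary hyperbolic fundamental group is the Kleinian manifold of a convex cocompact group (Thurston, see \cite{Mor84}).

\subsection{Gluing homeomorphisms}
Let $M$ be a compact complex with hyperbolic fundamental group $G$. Cut it along a two-sided subcomplex whose components are $\pi_1$-injective, with infinite quasiconvex fundamental groups, and let $T$ be the dual tree. Let $Y=\partial G$; if $M$ is a Kleinian manifold we may instead take $Y=\cbar$. Each vertex or edge $x$ of $T$ corresponds to a subset of $\widetilde M$. Let $Y_x$ be the intersection of its closure with $Y$.

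The two sides of an edge $e=(v,w)$ give two closed sets that cover $Y$ and meet in $Y_e=Y_v\cap Y_w\ne\emptyset$. Let $B_e$ be the one on the side away from a base vertex. The sets $B_e$ form a null family, because the lifts of the subcomplex are locally finite and uniformly quasiconvex.

\begin{lem}\label{lem:glue}
Given two such decompositions, let $\tau:T\to T'$ be an isomorphism. Let $f_v:Y_v\to Y'_{\tau v}$ be homeomorphisms such that, for each edge $e=(v,w)$, the maps $f_v$ and $f_w$ agree on $Y_e$ and carry it onto $Y'_{\tau e}$. Then the $f_v$ extend to a homeomorphism $Y\to Y'$.
\end{lem}

\begin{proof}
The $f_v$ define a bijection $f$ between the dense sets $\bigcup Y_v$ and $\bigcup Y'_v$. By symmetry it suffices to show that $f$ is uniformly continuous. Fix $\varepsilon>0$. Take a finite subtree $T_0$, containing the base vertex, such that $B'_{\tau e}$ has diameter less than $\varepsilon$ for each edge $e$ leaving $T_0$. The map $f$ is continuous on the compact set $Y_0=\bigcup_{v\in T_0}Y_v$.

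Let $x_n\to z$. If $z\notin Y_0$, then $z$ lies in one of the open sets $B_e\setminus Y_e$, and so do almost all $x_n$. If $z\in Y_0$, replace each $x_n\in B_e$ by a nearest point of $Y_e$. The new sequence lies in $Y_0$ and still tends to $z$, and the images have moved by less than $\varepsilon$. In both cases the oscillation of $f$ at $z$ is at most $2\varepsilon$.
\end{proof}

\section{Topological flexibility and obstructions to universality}\label{s:obstructions}

\subsection{Changing stretch factors}\label{ss:stretch}
Let $G\in\fG$ split over infinite cyclic subgroups. If $G$ is Kleinian, let $M$ be its Kleinian manifold, and suppose that the splitting is dual to a union $A$ of disjoint incompressible annuli. Otherwise, let $M$ be a compact graph of spaces for the splitting, and let $A$ be the union of the edge circles. Removing an open collar of $A$ leaves a space $N$, which contains two copies $A^\pm$ of $A$.

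Let $\widehat M\to M$ be a finite regular cover in which every component of $A$ is unwrapped with the same degree $m$. Each component then has the same number $k$ of preimages. Let $\widehat N$ be the preimage of $N$, and take also $k$ copies of $N$. For each component $A_i$ of $A$, join the $k$ preimages of $A_i^+$ in $\widehat N$ to the $k$ copies of $A_i^-$ by new collars. Likewise join the preimages of $A_i^-$ to the copies of $A_i^+$. Do this respecting the directions of the core curves and, in the Kleinian case, the orientations. Let $M_m$ be a component of the result, and put $G_m=\pi_1M_m$.

\begin{prop}\label{prop:stretch}
The group $G_m$ is hyperbolic, and is convex cocompact Kleinian if $G$ is. There is a homeomorphism $h_m:\partial G\to\partial G_m$, ambient in the Kleinian case, with the following property. Let $a$ generate an edge group of $G$, and let $a'$ be the corresponding generator in $G_m$. Then $h_m$ conjugates $a^m$ to $a'$ on the limit set of one adjacent vertex group, and conjugates $a$ to $a'$ on the limit set of the other.
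\end{prop}

\begin{proof}
Both $\widetilde M$ and $\widetilde M_m$ are trees of universal covers of components of $N$, joined by lifted collars. We define a homeomorphism $\widetilde M\to\widetilde M_m$ by moving outward from one piece. On each piece it is a lift of the identity of $N$. This lift matches each adjacent collar with a collar attached along the same component of $A^\pm$. The two pieces beyond these collars then cover the same component of $N$, and we choose a lift that matches the collars again.

On a lifted collar, use the coordinate along the core in which the generator is a unit translation. The maps on its two sides are $t\mapsto t+c$ and $t\mapsto t/m+c'$, and we interpolate linearly between them.

Two collars adjacent to a piece have commensurable stabilizers exactly when they stay at bounded distance in that piece. Our map preserves this relation. So a path in the new tree that is fixed by a nontrivial element comes from a path in the old tree whose edges all have the same line. Such paths have bounded length, since $G$ is hyperbolic. The new splitting is therefore acylindrical, and $G_m$ is hyperbolic. In the Kleinian case $M_m$ is orientable and irreducible with nonempty boundary, so it is a Kleinian manifold.

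The map extends to the closure of each piece and of each collar. Lemma~\ref{lem:glue} gives $h_m$, and the conjugacy property holds by construction.
\end{proof}

\begin{cor}\label{cor:stretch}
Let $G\in\fG$, and let $P_1\neq P_2$ be rigid pieces with a common point $p$. For arbitrarily large $m$ there are $G_m$ and $h_m$ as above with
\[
\alpha(h_m,P_1,p)/\alpha(h_m,P_2,p)=m^{\pm1}.
\]
\end{cor}

\begin{proof}
Let $e_1,e_2$ be the edges that join the two rigid vertices to their common cyclic vertex $w$. By separability we may pass to a subgroup of finite index in which $G_w=G_{e_2}$. Then $e_1$ and $e_2$ lie in different orbits.

Extend the JSJ splitting of the free factor to $G$, and collapse all edges outside the orbit of $e_2$. In the Kleinian case this splitting is dual to one annulus. The sets $P_1$ and $P_2$ lie in the limit sets of the two vertices adjacent to $e_2$. By residual finiteness, the generator $a$ of $G_{e_2}$ has arbitrarily large order $m$ in finite quotients of $G$, so Proposition~\ref{prop:stretch} applies.

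Finally, suppose that $a$ attracts to $p$. For a suitable $\lambda<1$ we have $d(a^nx,p)\asymp\lambda^n$ for $n\ge0$, locally uniformly for $x$ outside $\La_w$. The same holds for $a'$, and the two conjugacies give exponents with the stated ratio.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}\label{ss:example}
Let $S$ be a closed orientable hyperbolic surface. Let $\beta_0,\beta_1$ be non-separating simple closed geodesics that together fill $S$, and let $i$ be their intersection number. Let $M$ be the double of $S\times[0,1]$ along annular neighborhoods of $\beta_0\times\{0\}$ and $\beta_1\times\{1\}$, and let $A$ be the union of these two annuli. The edge groups form a malnormal family in $\pi_1S$, so $M$ is a Kleinian manifold.

The cover of $S$ with deck group $H_1(S;\Z/m)$ pulls back to a cover of $M$ that unwraps both annuli with degree $m$. Proposition~\ref{prop:stretch} gives groups $G_m$ with ambiently homeomorphic limit sets.

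Each $\La(G_m)$ is the closure of a tree of circles, and adjacent circles meet in the endpoints of a lift of $\beta_0$ or $\beta_1$. Every geodesic of $\widetilde S$ crosses such a lift. So if two points are removed from a circle, the two remaining arcs are still joined through an adjacent circle. It follows that the circles are exactly the rigid pieces. In particular $\La(G_m)$ is carpet-free. Its conformal dimension is one by \cite[Theorem 1.1]{CM22}.

Let $l$ be the pair in which two circles meet, and let $p\in l$. On each of the two circles, consider the intersections with other circles that are linked with $l$. They are endpoints of disjoint geodesics, so they are linearly ordered. Number them by $\Z$, increasing towards $p$. The generator of the stabilizer of $l$ shifts these numbers by $mi$ on one circle and by $i$ on the other. Hence pair number $mk$ on the first circle and pair number $k$ on the second lie at comparable distances from $p$, uniformly in $k\ge0$.

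A homeomorphism $\La(G_m)\to\La(G_{m'})$ preserves circles, their intersections and the numberings, up to a shift. A quasisymmetry also preserves comparability of distances from $p$. This forces $m=m'$. \qed

\subsection{The carpet obstruction}
The next proposition is the convex cocompact case of \cite[Theorem 5.6]{HL26}. We give a different construction, which works at any depth of the hierarchy.

\begin{prop}\label{prop:carpet}
If $\La\in\Xcc$ contains a carpet and $\La\ne\cbar$, then the members of $\Xcc$ ambiently homeomorphic to $\La$ fall into infinitely many quasisymmetry classes.
\end{prop}

We need a variant of \cite[Proposition 5.3]{HL26}. Peripheral circles of a carpet in $\cbar$ are oriented as boundaries of the complementary disks.

\begin{lem}\label{lem:whyburn}
Let $C,C'\subset\cbar$ be carpets. Suppose that some orientation-preserving homeomorphisms from peripheral circles of $C$ to peripheral circles of $C'$ are declared \emph{admissible}. Suppose that each peripheral circle of either carpet has an admissible partner inside every open set that meets the other carpet. Then every admissible map extends to a homeomorphism $C\to C'$ that is admissible on all peripheral circles.
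\end{lem}

\begin{proof}
By Whyburn's theorem \cite{Why58}, a homeomorphism between peripheral circles extends to the carpets. The same holds for orientation-preserving maps prescribed on finitely many circles. To see this, collapse the other peripheral disks to points (Moore's theorem), and extend the given maps to a homeomorphism of the resulting planar surfaces. Cut the surfaces into disks along corresponding arcs that avoid the countably many collapsed points, and apply Whyburn's theorem in each disk.

Let $f_1$ extend the given map, and call its two circles settled. Enumerate the peripheral circles of both carpets. Given $f_n$, take the first unsettled circle together with its partner under $f_n$. Call them $J\subset C$ and $J'=f_n(J)$. Surround $J$ by a Jordan curve in $C$ that misses all peripheral circles, and let $V_n$ be the subcarpet it bounds on the side of $J$. Take the curve so close to $J$ that $V_n$ misses the settled circles and the earlier curves, and that $V_n$ and $f_n(V_n)$ lie within $1/n$ of $J$ and $J'$.

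By the first paragraph we can change $f_n$ in $V_n$, keeping it on the bounding curve, so that both $J$ and $J'$ acquire admissible partners. This defines $f_{n+1}$, and these four circles become settled.

No circle occurs twice as $J$ or as $J'$, so the diameters of $V_n$ and $f_n(V_n)$ tend to zero. Each later $V_m$ lies in $V_n$ or is disjoint from it. Hence $(f_n)$ and $(f_n^{-1})$ converge uniformly, and the limit is the required map.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:carpet}]
Let $M$ be the Kleinian manifold. By (H1), repeated cutting along disks and annuli yields a $\pi_1$-injective acylindrical submanifold $N$ whose limit set is a terminal carpet. Push $N$ into the interior of $M$, and let $W$ be the closure of its complement.

By \cite{Mye82}, $N$ contains a knot whose exterior is irreducible, boundary-irreducible, atoroidal and acylindrical. Double the exterior along $\partial N$, and apply Thurston's Dehn filling theorem with symmetric slopes. This gives manifolds $N_n$, obtained from $N$ by surgery on the knot, that are hyperbolic with geodesic boundary $\partial N_n=\partial N$ and contain closed geodesics of length tending to $0$. The translation lengths in the M\"obius symmetry group of a round carpet limit set are bounded below. So by (H3), each quasisymmetry class contains only finitely many of the carpets $\La(\pi_1N_n)$.

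Put $M_n=W\cup N_n$. The boundary subgroups of $\pi_1N_n$ form a malnormal family, so the splitting along $\partial N_n$ is acylindrical. The manifold $M_n$ is irreducible and has nonempty boundary. It is therefore a Kleinian manifold.

We apply Lemma~\ref{lem:glue} to the sphere, for $M$ and $M_n$ cut along $\partial N$, defining the vertex maps outward from a base vertex. At a lift of a component of $W$ we use a lift of the identity. At a lift of $N$ we use Lemma~\ref{lem:whyburn}, where the admissible maps are the boundary values of lifts of the identity of $\partial N$. Its hypothesis holds because each orbit of peripheral circles is null and accumulates on the whole carpet. An admissible map determines the lift of the identity on the next piece of $W$, and such a lift is admissible on all adjacent circles. So the construction continues, and the limit set $\La_n$ of $M_n$ is ambiently homeomorphic to $\La$.

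Terminal carpets are defined topologically, so $\La(\pi_1N_n)$ is a terminal carpet of $\La_n$. Each limit set has finitely many orbits of terminal carpets. Hence only finitely many $\La_n$ lie in any one quasisymmetry class.
\end{proof}

\section{Topological rigidity}\label{s:rigidity}

We prove Theorem~\ref{thm:D}. If $X$ is terminal, it follows from (H3). So let $P$ belong to a rigid vertex of the JSJ tree of $X$. Let $\Gamma$ be its stabilizer, and let $H\supset\Gamma$ be the group in the theorem. By (H1) we may assume, inductively, that the theorem holds for the rigid pieces of $\partial\Gamma=P$. In this section, \emph{cofinite} refers to the action of $\Gamma$.

The pair $(P,\cL)$ has the following property.
\begin{itemize}
\item[(R)] Let $\xi,\xi'\in P$. A locally constant function on $P\setminus\{\xi,\xi'\}$ that is constant on $l\setminus\{\xi,\xi'\}$ for every $l\in\cL$ is constant.
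\end{itemize}
Indeed, extend the function by a constant over each branch. The branches are disjoint and null, so the extension is locally constant on $X\setminus\{\xi,\xi'\}$. And $\{\xi,\xi'\}$ does not separate $P$.

\subsection{Pinned sets and tame sets}
Let $\pi$ be an equivariant map that sends each ordered triple of distinct points of $P$ to a center of the corresponding ideal triangle in a Cayley graph of $\Gamma$. Two triples are \emph{equivalent}, $t\sim t'$, if
\[
\sup_{h\in H}d\big(\pi(ht),\pi(ht')\big)<\infty .
\]
This is an $H$-invariant equivalence relation.

A finite subset of $P$ is \emph{pinned} if its $H$-orbit is cofinite. The triples in a pinned set are pinned and equivalent, so a pinned set with at least three points has a well-defined \emph{class}. Conversely, the union of two equivalent pinned triples is pinned, because $\pi$ is proper on a cofinite set of triples.

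\begin{lem}\label{lem:key}
Let $K\le\Gamma$ be finitely generated and non-elementary, and suppose that $K$ preserves the class of a pinned triple $t$. Then the restrictions of the elements of $H$ to $\La(K)$ are uniformly quasi-M\"obius, and every triple in $\La(K)$ is equivalent to $t$.
\end{lem}

\begin{proof}
Form a graph with vertex set $Ht$ and edges $\{ht,hst\}$, where $h\in H$ and $s$ runs over a finite generating set of $K$. The group $H$ acts on it. The action of $\Gamma$ is free on vertices, and cofinite on vertices and edges, so the graph is locally finite. The stabilizer in $\Gamma$ of a component acts cocompactly on it. It is thus finitely generated, and quasiconvex by (H2). Hence $\pi$ is a quasi-isometric embedding on each component, with uniform constants.

Let $Y$ be the component of $t$. It contains $Kt$, so $\pi(Y)$ accumulates on all of $\La(K)$. Each $h\in H$ maps $Y$ isomorphically onto a component. So $\pi(y)\mapsto\pi(hy)$ is a quasi-isometric embedding of $\pi(Y)$, with uniform constants. Its boundary map is $h$, since $\pi(y_n)\to\xi$ exactly when every neighborhood of $\xi$ eventually contains at least two entries of $y_n$. Quasi-isometric embeddings have quasi-M\"obius boundary maps and coarsely preserve centers, which gives both claims.
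\end{proof}

In this situation we call $\La(K)$ and its infinite subsets \emph{tame}. A tame set has a class, that of all its triples. Our goal is to show that $P$ is tame.

\subsection{Cuts}
Suppose in this subsection that $P$ is disconnected. A \emph{cut} is a nonempty proper clopen subset $U\subset P$. A line of $\cL$ \emph{crosses} $U$ if exactly one of its points lies in $U$. The \emph{weight} $\wt(U)$ is the number of crossing lines, which is finite because $\cL$ is null. We add cuts as $\Z/2$-valued functions, modulo constants.

A cut is \emph{thin} if it is not a sum of cuts of smaller weight. This notion is borrowed from Dicks and Dunwoody \cite{DD89}. For free groups, finiteness statements like Lemma~\ref{lem:thin} are due to Cashen and Macura \cite{CM11}.

\begin{lem}\label{lem:three}
Every cut has weight at least $3$.
\end{lem}

\begin{proof}
Weights $0$ and $1$ contradict (R), applied after removing the crossing line if there is one. Suppose that $U$ is crossed by exactly two lines $l,l_1$, whose stabilizers are generated by $a,b$. Then $V=U+bU$ is crossed by exactly $l$ and $bl$.

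As $j\to\infty$, the fixed points of $ba^j$ tend to one point of $bl$ and one point of $l$. These two points do not form a line, and $\cL$ is null. So we can choose $g=ba^j$ whose attracting and repelling points $g^+,g^-$ do not form a line of $\cL$. Note that $gl=bl$.

Let $\phi_k$ be the indicator function of $g^kV$ or of its complement, chosen to vanish at $g^-$ if $k\ge0$ and at $g^+$ if $k<0$. Then $\phi^+=\sum_{k\ge0}\phi_k$ is locally constant away from $g^+$, and $\phi^-=\sum_{k<0}\phi_k$ is locally constant away from $g^-$. The function $\phi_k$ is crossed by $g^kl$ and $g^{k+1}l$, so each of $\phi^\pm$ is crossed by $l$ alone. By (R), $\phi^++\phi^-$ is constant. Hence $\phi^+$ extends to a locally constant function on $P$, which gives a cut of weight $1$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:thin}
For each $n$, the set of thin cuts of weight $n$ is cofinite.
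\end{lem}

\begin{proof}
Suppose that $U_k$ are thin cuts of weight $n$ in distinct orbits. By Lemma~\ref{lem:three}, a cut is determined up to complement by its crossing lines. As $\cL$ is null, the $2n$ endpoints of the lines crossing $U_k$ cannot be made uniformly separated by translating them. So the tree approximating their convex hull has an interior edge whose length is unbounded in $k$.

Translate the midpoint of that edge to the base point and pass to a subsequence. The $2n$ points then converge to two points $\xi\ne\xi'$, and each of these attracts at least two of them. A crossing line with one end near $\xi$ and the other near $\xi'$ must eventually equal $\{\xi,\xi'\}$. Every other crossing line shrinks to $\xi$ or to $\xi'$, together with its branch. In particular, at least one crossing line shrinks to each of the two points.

Choose disjoint open neighborhoods $O,O'$ of $\xi,\xi'$ in $P$ such that no line of $\cL$ other than $\{\xi,\xi'\}$ meets both. The compact set $P\setminus(O\cup O')$ lies in one component of $X\setminus\{\xi,\xi'\}$. By local connectedness it lies in a continuum $E$ inside that component. If $\{\xi,\xi'\}\in\cL$, this component misses its branch. So for large $k$, the set $E$ misses the branches of all lines crossing $U_k$. The indicator of $U_k$ extends to a locally constant function outside those branches, so it is constant on $P\setminus(O\cup O')$.

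After passing to the complement, $U_k$ is therefore the disjoint union of the cuts $U=U_k\cap O$ and $U'=U_k\cap O'$. A line other than $\{\xi,\xi'\}$ crosses at most one of them, and it then crosses $U_k$. Thus $\wt(U)+\wt(U')\le n+2$. By Lemma~\ref{lem:three} both weights are less than $n$, so $U_k$ is not thin.
\end{proof}

Fix $n$ larger than the weights of the cuts given by the edges of a Grushko tree of $\Gamma$. Let $\cC$ be the set of thin cuts of weight at most $n$. It is $H$-invariant, cofinite and closed under complements, and every edge cut is a sum of its members. The endpoints of the lines crossing $C\in\cC$ form a pinned set, whose class we call the class of $C$. We record three properties.
\begin{itemize}
\item[(C1)] For each $\delta>0$, all but finitely many $C\in\cC$ have a side of diameter less than $\delta$. Every nonempty open set contains a member of $\cC$.
\item[(C2)] The members of $\cC$ separate the components of $P$. A point that is a component has a neighborhood basis in $\cC$.
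\item[(C3)] If the $H$-orbit of a pair $(C,C')$ is cofinite, then $C$ and $C'$ have the same class.
\end{itemize}
Property (C1) follows from the convergence property and minimality, and (C3) is immediate. The first part of (C2) holds because edge cuts separate components. For the second, let $z$ be an end of the tree. There are translates $g_kU$ of one edge cut $U=\sum C_i$ that contain $z$ and shrink to it. Along a subsequence, one side of each $g_kC_i$ shrinks to $z$. The sum of these small sides is $g_kU$, so one of them contains $z$.

\subsection{Patterns on the components}
Let $Z$ be a nontrivial component of $P$. If $Z\ne P$, the members of $\cC$ disjoint from $Z$ cover $P\setminus Z$ by (C2), and form a null family by (C1). Let $\cC_Z$ be the set of maximal ones. It is a locally finite cover of $P\setminus Z$, since the small members near a point all lie in any one member containing that point. The group $\Gamma_Z$ acts cocompactly on $P\setminus Z$, so it acts cofinitely on $\cC_Z$.

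The next lemma replaces $P\setminus Z$ by a pattern on $Z$. The clusters in its proof play the role of the ivy buds of \cite{HL26}.

\begin{lem}\label{lem:pattern}
Each nontrivial component $Z$ carries a family $\cQ_Z$ of limit sets of quasiconvex subgroups of $\Gamma_Z$, with these properties.
\begin{enumerate}
\item Each member of $\cQ_Z$ is a line of $\cL$ or is tame.
\item The union of the families $\cQ_Z$ is $H$-invariant and cofinite.
\item Property \textup{(R)} holds for $(Z,\cQ_Z)$.
\item If $Z\ne P$, each cut in $\cC_Z$ has the class of a tame member of $\cQ_Z$.
\end{enumerate}
\end{lem}

\begin{proof}
If $Z=P$, take $\cQ_Z=\cL$. Otherwise, join two members of $\cC_Z$ if they intersect or if some line of $\cL$ meets both. This graph is locally finite, and $\Gamma_Z$ acts cofinitely on it. The union of these graphs over all $Z$ is $H$-invariant, so by (C3) adjacent cuts have the same class.

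A \emph{cluster} $W$ is the union of the cuts in one component of the graph. The clusters partition $P\setminus Z$ into open sets. Each line of $\cL$ lies in $Z$ or in a single cluster. The stabilizer $K_W\le\Gamma_Z$ acts cocompactly on the corresponding component of the graph. So it is finitely generated, and $\overline W=W\cup\La(K_W)$.

If $K_W$ were elementary, the indicator of $W$ would contradict (R). So Lemma~\ref{lem:key} shows that $\La(K_W)$ is tame, with the class of the cuts in $W$. Let $\cQ_Z$ consist of the sets $\La(K_W)=\overline W\cap Z$ and the lines of $\cL$ in $Z$. Then (1), (2) and (4) hold.

For (3), take a function on $Z\setminus\{\xi,\xi'\}$ as in (R). Extend it to each cluster $W$ by its value on $\La(K_W)\setminus\{\xi,\xi'\}$. The sets $\overline W$ form a null family by (N), so the extension is locally constant. By (R) for $(P,\cL)$, it is constant.
\end{proof}

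\subsection{Surface pieces}
The last step of the following proof is the linking argument of \cite[Lemma 21]{KK00} and \cite[\S6.2]{HL26}.

\begin{lem}\label{lem:hanging}
If $u$ is a hanging vertex of the JSJ tree of $Z$, then $\La_u$ is tame. If $Z$ is a circle, then $Z$ is tame.
\end{lem}

\begin{proof}
We treat a circle as a hanging vertex $u$ without edges. Let $S$ be the surface of $u$. Collapsing each branch at $u$ to a point, which we call a \emph{cusp}, defines a map $\rho$ from $Z$ onto a circle.

A \emph{chord} is a pair of cusps, or the pair of fixed points of a non-peripheral element of $\Gamma_u$. We draw it in $\widetilde S$ as the common perpendicular of two boundary geodesics, or as an axis. A chord is \emph{good} if its $H$-orbit is cofinite and consists of chords, at the various vertices in $Hu$. We may assume that $\rho(Q)$ is never the whole circle for $Q\in\cQ_Z$, since otherwise $\La_u\subset Q$ is tame.

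\smallskip
\emph{Step 1: every chord $c\subset\rho(Q)$, with $Q\in\cQ_Z$, is good.}
The convex hulls of $Q$ and $\La_u$ come uniformly close whenever $\rho(Q)$ has at least two points. So such pairs $(u,Q)$ form a cofinite set. This settles the case $\rho(Q)=c$, in which $Q$ is a line or $c$ is a pair of cusps.

Otherwise $Q$ is tame. Let $t$ be a pinned triple in its class, and let $t'\subset Q$ be a triple on which $\rho$ is injective. For every $h\in H$, the point $\pi(ht')$ is uniformly close to $\pi(ht)$ and to the convex hulls of $hQ$ and $\La_{hu}$. So the $H$-orbit of $(u,Q,t)$ is cofinite. Let $J\le H$ be its stabilizer.

By Lemma~\ref{lem:key}, $J$ is equicontinuous on $Q$, hence on $\rho(Q)$. So each complementary interval of $\rho(Q)$ has a finite $J$-orbit. A subgroup of finite index in $J$ then fixes one such interval and preserves the linear order on $\rho(Q)$. An equicontinuous group of increasing homeomorphisms of a compact subset of $\mathbb R$ is trivial, because a nontrivial orbit would be monotone and would converge. Thus $Jc$ is finite, and the $H$-orbit of $(u,t,c)$ is cofinite.

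Images of cusps are cusps. Suppose that $c$ is the axis of $a\in\Gamma_u$, and let $h\in H$. The elements $ha^k(u,t,c)=(hu,ha^kt,hc)$, for $k\in\Z$, lie in finitely many $\Gamma$-orbits. So a nontrivial element of $\Gamma_{hu}$ preserves $hc$, and $hc$ is a chord.

\smallskip
\emph{Step 2: every closed geodesic of $S$ is crossed by a good chord.}
For a boundary geodesic we mean that a good chord ends on it. Let $l$ be the line of a lift. It divides $Z$ into two sides, which in the peripheral case are $B_l\setminus l$ and $Z\setminus B_l$. By Lemma~\ref{lem:pattern}(3), some $Q=\La(K)\in\cQ_Z$ meets both sides.

The points of $\rho(Q)$ that are not cusps are limit points of $K\cap\Gamma_u$. So if $\rho(Q)$ contains a cusp, then cusps are dense in $\rho(Q)$. If it does not, then $Q=\La(K\cap\Gamma_u)$, and axes are dense among the pairs in $Q$. In both cases $\rho(Q)$ contains the required chord.

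\smallskip
\emph{Step 3.}
The subsurface filled by a family of chords can grow only finitely many times. So finitely many $H$-orbits of good chords cross every closed geodesic of $S$. Let $\mathcal A$ consist of these orbits and of the boundary geodesics, at all vertices in $Hu$. The members at $u$ cut $\widetilde S$ into compact convex polygons, so their union is connected.

Whether two members intersect depends only on the cyclic order of their ends. So does the order in which disjoint members meet a given one. Hence $H$ preserves both relations. The intersecting pairs $(c,c')$ form a cofinite set. Each such pair thus gives a pinned set with at least four points, namely the endpoints of the axes and boundary geodesics that define $c$ and $c'$.

We claim that intersecting pairs $(c,c')$ and $(c,c'')$ have the same class. If $c$ is a segment, it meets finitely many members, so the orbit of $(c,c',c'')$ is cofinite. If $c$ is a complete geodesic, count the members that are disjoint from $c'$ and $c''$ and meet $c$ between them. This number is finite and $H$-invariant. If $hc'$ and $hc''$ met $hc$ far apart, the translates of $hc'$ under $\Gamma_{hc}$ would make it large. This proves the claim.

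By connectedness, all intersecting pairs at $u$ have the same class. So $\Gamma_u$ preserves this class, and Lemma~\ref{lem:key} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
First, an observation. If a group containing $\Gamma$ is uniformly quasi-M\"obius and preserves $\cL$, then every finite union of lines of $\cL$ has a cofinite orbit. Indeed, the mutual distances of the axes stay bounded along the orbit, and the axes form a locally finite family.

\begin{lem}\label{lem:component}
Every nontrivial component $Z$ of $P$ is tame.
\end{lem}

\begin{proof}
The circle is covered by Lemma~\ref{lem:hanging}. If $Z$ is a terminal carpet, apply (H3) to each of the finitely many $\Gamma$-orbits of components in $HZ$. It shows that every finite subset of $Z$ is pinned, so Lemma~\ref{lem:key} applies to $\Gamma_Z$.

Otherwise $Z$ has a JSJ tree. Let $u$ be a rigid vertex. The induction hypothesis and the observation apply at each vertex in $Hu$. They show that finite unions of lines of edges at $u$ are pinned, so $\La_u$ is tame by Lemma~\ref{lem:key}. With Lemma~\ref{lem:hanging}, every non-cyclic vertex now has a class. It suffices to show that all neighbors of a cyclic vertex $w$ have the same class. Then all the classes agree, $\Gamma_Z$ preserves the common class, and Lemma~\ref{lem:key} applies.

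Write $\La_w=\{\xi,\xi'\}$. Consider a null family of closed sets that are disjoint from $\La_w$, invariant under a nontrivial subgroup of $\Gamma_w$. Its members have uniformly bounded projections to the axis of $w$, since those meeting a compact fundamental domain stay in a compact subset of $Z\setminus\La_w$. By cofiniteness, the bounds we get in this way below are uniform over $Hw$.

Let $q$ lie in the component of $Z\setminus\La_w$ that corresponds to the neighbor $u$. Either $q\in\La_u$, or $q$ lies in a branch $B$ at $u$ that is disjoint from $\La_w$. In the second case pick $q_1\in B\cap\La_u$. For each $h\in H$, the points $hq$ and $hq_1$ lie in one branch at $hu$, so their projections to the axis of $hw$ are uniformly close. In both cases, the triple $(\xi,\xi',q)$ has the class of $u$.

Now let $Q\in\cQ_Z$ and $q,q'\in Q\setminus\La_w$. If $Q$ misses $\La_w$, the same argument gives $(\xi,\xi',q)\sim(\xi,\xi',q')$. If not, then $Q$ contains $\La_w$ and is tame, and the equivalence holds again. So the class of $(\xi,\xi',q)$ is a locally constant function of $q\in Z\setminus\La_w$ that is constant on each $Q\setminus\La_w$. By Lemma~\ref{lem:pattern}(3), it is constant.
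\end{proof}

If $P$ is connected, we are done. Otherwise, Lemmas~\ref{lem:component} and \ref{lem:pattern}(4) show that for each $Z$, all cuts in $\cC_Z$ have the same class. We claim that nested cuts $C'\subsetneq C$ in $\cC$ have the same class. By (C1), the members of $\cC$ inside $C$ form a null family. So only finitely many lie between $C'$ and $C$, and we may assume that $C'$ is maximal among the proper subcuts of $C$ in $\cC$.

Suppose that the classes differ. By (C3), the orbit $H_CC'$ is infinite. It consists of maximal proper subcuts of $C$, none of which has the class of $C$, and it accumulates at some point $z\in C$. By maximality, no proper subcut of $C$ in $\cC$ contains $z$. By (C2), $z$ lies in a nontrivial component $Z$, and it follows that $P\setminus C\in\cC_Z$.

Take $C''\in H_CC'$ very close to $z$. It is small, so it is disjoint from $Z$ and lies in some $D\in\cC_Z$. The family $\cC_Z$ is null and its members are closed sets missing $z$. So $D$ is also small and close to $z$, which gives $D\subsetneq C$ and hence $C''=D$. But $D$ and $P\setminus C$ have the same class. This contradiction proves the claim.

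Given two cuts in $\cC$, we can choose sides that intersect. By (C1) the intersection contains a third cut. So all cuts have the same class, and Lemma~\ref{lem:key} applies with $K=\Gamma$. \qed

\subsection{Exponents}\label{ss:exponents}
Fix $G,G'\in\fG$, and consider the JSJ trees of all non-terminal nontrivial components of their boundaries. Realize each splitting by a compact graph of spaces, and let $X_v$ be the lift of the vertex space at $v$. For a cyclic vertex $w$, take $X_w=\mathbb R$, with a generator of the stabilizer of $w$ acting by a unit translation.

\begin{prop}\label{prop:slopes}
There is a positive function $\ell$, with finitely many values, on the edges at rigid vertices, with the following property. Let $h$ be a homeomorphism between the two boundaries, or of one of them, that is quasisymmetric on every embedded carpet. Let $u$ be a rigid vertex. Then $h|\La_u$ is the boundary map of a quasi-isometry $X_u\to X_{hu}$. Along each edge $e=(u,w)$, this quasi-isometry is close to an affine map $X_w\to X_{hw}$ of slope $\pm\ell(e)/\ell(he)$. All constants are independent of $h$, $u$ and $e$.
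\end{prop}

\begin{proof}
Consider the groupoid of homeomorphisms between the sets $\La_u$ that preserve the families of lines and are quasisymmetric on carpets. In each isomorphism class pick one vertex $u$, with group $H$ as in Theorem~\ref{thm:D}.

Let $y$ be an ordered pair of distinct lines at $u$. By Theorem~\ref{thm:D} and the observation above, the stabilizer of $u$ acts cofinitely on $Hy$, and also on the $H$-orbit of any pair of elements of $Hy$. So finitely many $H$-orbits of edges turn $Hy$ into a connected locally finite graph $Y_u$. Transport this graph to the other vertices of the class by the groupoid. By Theorem~\ref{thm:D} at those vertices, each vertex group acts properly and cocompactly on its graph. Each $h$ induces an isomorphism $Y_u\to Y_{hu}$ with boundary map $h$.

For $e=(u,w)$, let $\ell(e)$ be the stable translation length on $Y_u$ of a generator of the edge group, divided by the index of that group in the stabilizer of $w$. The distance in $Y_u$ between points with coordinates $s,s'\in X_w$ is $\ell(e)|s-s'|+O(1)$. An isometry $Y_u\to Y_{hu}$ therefore has the stated slope. The constants are uniform because there are finitely many orbits of vertices and edges.
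\end{proof}

Let $p\in\La_w$. There is $\kappa(w)>0$ such that $d(x,p)\asymp\exp(-\kappa(w)|s|)$, for $x$ near $p$ with projection $s\in X_w$. So the exponents of the introduction exist, and for $e=(u,w)$ they are
\begin{equation}\label{eq:exponent}
\alpha(h,\La_u,p)=\frac{\kappa(hw)}{\kappa(w)}\cdot\frac{\ell(e)}{\ell(he)} .
\end{equation}
Exponents multiply under composition, so balanced homeomorphisms form a groupoid. A quasisymmetry is balanced. Indeed, two rigid pieces through $p$ contain sequences tending to $p$ at comparable distances, and the images of these sequences stay at comparable distances from $hp$.

\section{Quasi-isometries between colored surfaces}\label{s:surfaces}

The next lemma is in the line of \cite{BN08}. Closely related statements appear in \cite{CM17} and \cite[Theorem 7.1]{HL26}. We need arbitrary boundary lengths, and give a direct proof.

\begin{lem}\label{lem:surface}
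Let $S,S'$ be compact Riemannian surfaces with nonempty boundary and negative Euler characteristic. Orient their universal covers. Color the boundary lines of both covers by one finite set, invariantly under subgroups of finite index, so that every color occurs in both. Let $\iota$ be an orientation-preserving isometry between a line of $\partial\widetilde S$ and a line of $\partial\widetilde S'$ of the same color.

Then there is a quasi-isometry $\widetilde S\to\widetilde S'$ that induces a bijection of boundary lines preserving colors and cyclic order. It is close to an orientation-preserving isometry on each boundary line, and close to $\iota$ on the given one. All constants are independent of $\iota$.
\end{lem}

\begin{proof}
Cut the surfaces into hexagons by disjoint arcs, and lift. A \emph{sector} is one side of a lifted arc. It is bounded by a left ray and a right ray, which lie in boundary lines and start at the ends of the arc. To \emph{split} a sector is to remove the hexagon next to its arc. This leaves two sectors with a boundary line between them. Repeated splitting gives a row of sectors separated by lines.

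There is $b$ such that every sector can be split at most $b$ times so that a line of any prescribed color appears in the row. A \emph{string} is a block of consecutive sectors in a row obtained from one sector by at most $b$ splittings. Let $d$ bound the lengths of the boundary sides of the hexagons.

A \emph{matched pair} consists of a string in each cover, an isometry between their left boundary lines, and an isometry between their right boundary lines. We require the isometries to match the starting points of the outer rays up to an error of $(b+1)d$. We subdivide a matched pair in three steps.
\begin{enumerate}
\item Split every sector, and then split every resulting sector. Next, split the leftmost sector of whichever row lags behind, until the error on the left is at most $d$. Do the same on the right.
\item Split inner sectors until both rows have the same number $n$ of sectors. Call them $A_1,\dots,A_n$ and $A'_1,\dots,A'_n$, with separating lines $l_i$ and $l'_i$.
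\item For each $i<n$, split $A_i$ at most $b$ times to produce a line $k_i$ with the color of $l'_i$. Split $A'_{i+1}$ at most $b$ times to produce a line $k'_i$ with the color of $l_i$.
\end{enumerate}
The sequences $k_1,l_1,\dots,k_{n-1},l_{n-1}$ and $l'_1,k'_1,\dots,l'_{n-1},k'_{n-1}$ have the same colors. They cut each row into $2n-1$ strings, which we pair in order. On the two outer lines we keep the old isometries, and the error is at most $d+bd$. On each of the two rays of a new line we use the orientation-preserving isometry that matches the starting points. The new pairs are thus matched. The total number of splittings is uniformly bounded, so the two isometries used on a new line are uniformly close.

To start, take an arc ending on the domain of $\iota$, and an arc ending within $d$ of the corresponding point. The two sides of each arc form a row of two sectors. Treat these rows as a matched pair, with $\iota$ on both outer lines, and subdivide forever.

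The hexagons removed in subdividing one pair form a cell of bounded diameter in each cover. The cells exhaust both covers. Adjacent hexagons lie in the same cell or in the cells of a parent and a child, and every cell touches the cell of its parent. So both covers are uniformly quasi-isometric to the tree of matched pairs. The resulting quasi-isometry follows the chosen isometries along all rays.
\end{proof}

\section{Universality}\label{s:universality}

Fix $G,G'\in\fG$. Let $\cH$ be the groupoid of all balanced homeomorphisms between their boundaries, including self-maps. In the Kleinian case we also allow $\cH$ to be the subgroupoid of maps that extend to orientation-preserving homeomorphisms of $\cbar$. Either way, $\cH$ contains $G$ and $G'$. It therefore has finitely many orbits on the edges of the JSJ trees of the components.

\subsection{Quasisymmetric universality}
The vertex-by-vertex construction below follows \cite{BN08,CM17,HL26}.

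\begin{prop}\label{prop:qi}
Let $h\in\cH$ map a non-terminal nontrivial component $Z$ to $Z'$. Let $v_0$ be a non-hanging vertex of the JSJ tree of $Z$. Then there is a quasisymmetry $f:Z\to Z'$, induced by a quasi-isometry of the stabilizers, with the following property. For each non-hanging vertex $v$, some $h_v\in\cH$ agrees with $f$ on $\La_v$ and on the edges at $v$. Moreover $h_{v_0}=h$.
\end{prop}

\begin{proof}
For a cyclic vertex $w$, let $\ell(w)$ be the sum of $\ell(e)$ over the edges that join $w$ to rigid vertices. If there are none, put $\ell(w)=1$. Rescale $X_w$ by the factor $\ell(w)$. Give the surfaces of the hanging vertices metrics for which their boundary lines are attached isometrically to the lines $X_w$.

Let $g\in\cH$. Since $g$ is balanced, \eqref{eq:exponent} shows that the ratios $\ell(e)/\ell(ge)$ are equal for all edges $e$ from $w$ to rigid vertices. They are therefore equal to $\ell(w)/\ell(gw)$. So at every rigid vertex, the quasi-isometry of Proposition~\ref{prop:slopes} is now uniformly close to an \emph{isometry} on each adjacent line.

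We define a tree isomorphism $\tau$ and maps $X_v\to X_{\tau v}$, moving outward from $v_0$. At a cyclic vertex $w$ the map will be an isometry, with the direction given by $h_w$, and $\tau$ will agree with $h_w$ on the edges at $w$. At $v_0$ we use $h$.

Suppose that $w$ has been treated. Let $u$ be an untreated neighbor, and put $u'=h_wu$.

If $u$ is rigid, compose $h_w$ with an element of the stabilizer of the edge $(\tau w,u')$. We can choose this element so that the quasi-isometry $X_u\to X_{u'}$ is uniformly close, along $X_w$, to the isometry already chosen. Call the composition $h_u$. For every other neighbor $w_1$ of $u$, put $h_{w_1}=h_u$.

If $u$ is hanging, orient $X_u$ and $X_{u'}$ so that $h_w$ respects the cyclic orders. Color each boundary line by the $\cH$-orbit of its edge together with the induced orientation of the line. The same colors occur on both sides, because $h_w\in\cH$. Apply Lemma~\ref{lem:surface}, with $\iota$ the isometry chosen on $X_w$. The resulting map preserves colors. So for every other neighbor $w_1$ of $u$, some $h_{w_1}\in\cH$ acts on the edge $(u,w_1)$ and on its line as this map does.

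In both cases, choose on $X_{w_1}$ an isometry uniformly close to the map on $X_u$, and continue.

The vertex maps are uniform quasi-isometries, and they agree across edges up to a uniformly bounded error. The same holds for their quasi-inverses. They therefore assemble into coarsely Lipschitz maps between the two trees of spaces, which are coarse inverses of each other. Let $f$ be the boundary map.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:C}]
A quasi-isometry has a quasisymmetric boundary map, which is balanced. Conversely, let $h$ be balanced. The stabilizers of corresponding nontrivial components are quasi-isometric. This follows from Proposition~\ref{prop:qi} for non-terminal components and from \cite{Pau96} for terminal carpets, and it is clear for circles. If the boundaries are connected, we are done. If not, both groups have infinitely many ends and the same quasi-isometry types of one-ended factors. They are then quasi-isometric by \cite{PW02}.
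\end{proof}

\subsection{Quasiconformal universality: components}
Now let $G,G'$ be Kleinian. A quasiconformal map of $\cbar$ restricts to a balanced ambient homeomorphism, so only the converse remains. After replacing $G'$ by its mirror image if necessary, we assume that the ambient groupoid $\cH$ contains a map $\La(G)\to\La(G')$.

A \emph{face} of a nontrivial component $Z$ is a component of $\cbar\setminus Z$. Its stabilizer is a cocompact quasi-Fuchsian group, and the faces are uniform quasidisks. The \emph{color} of a face is its $\cH$-orbit.

\begin{prop}\label{prop:qc}
Let $\Delta,\Delta'$ be faces of $Z,Z'$ with the same color. There is a quasiconformal map of $\cbar$ that takes $Z$ to $Z'$ and $\Delta$ to $\Delta'$, and preserves the colors of all faces of $Z$. Its dilatation is bounded in terms of $G$ and $G'$. On each face it is a uniformly bi-Lipschitz diffeomorphism for the hyperbolic metrics.
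\end{prop}

\begin{proof}
Let $h\in\cH$ take $\Delta$ to $\Delta'$. We first find a quasisymmetry $f:Z\to Z'$ that maps the oriented boundary of each face to that of a face of the same color, and $\partial\Delta$ to $\partial\Delta'$. For a terminal carpet, take $f=h$. For a circle, take any quasisymmetry with the same orientation as $h$.

Otherwise, the JSJ annuli lift to strips. The two boundary arcs of a strip lie in two different faces, which we say \emph{cross} the corresponding edge $e$. These are the only faces whose boundaries meet both sides of the line of $e$. Their oriented boundaries run through a given side in opposite directions. So a face crossing $e$ is determined by this direction.

The vertices whose pieces meet a face $D$ span a subtree $T_D$, whose edges are the edges crossed by $D$. The sets $\partial D\cap\La_v$, for $v\in T_D$, have dense union in $\partial D$. At a hanging vertex $u$ there are exactly two faces. Each crosses all the edges at $u$, and their boundaries induce the two cyclic orders of $\La_u$.

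Apply Proposition~\ref{prop:qi} with $v_0\in T_\Delta$. For a face $D$ and a non-hanging vertex $v\in T_D$, put $D_v=h_v(D)$. For a hanging vertex $v\in T_D$, let $D_v$ be the face at $fv$ that induces the image under $f$ of the cyclic order given by $D$. If $v,v_1\in T_D$ are adjacent, then $D_v$ and $D_{v_1}$ cross the same edge in the same direction, so they are equal.

Thus $D'=D_v$ does not depend on $v$, and it has the color of $D$. At each vertex, $f$ matches the edges crossed by $D$ with those crossed by $D'$, and $\partial D\cap\La_v$ with $\partial D'\cap\La_{fv}$. So $f$ maps $\partial D$ onto $\partial D'$, preserving orientation. The same argument for $f^{-1}$ shows that $D\mapsto D'$ is a bijection.

Extend $f$ to each face by the Douady--Earle extension \cite{DE86}. The faces form a null family of uniform quasidisks. So the result is a homeomorphism of $\cbar$ that is quasisymmetric on $Z$, and uniformly quasisymmetric on the closures of the faces. Such a map is quasiconformal, by \cite[Theorem 4.4]{Hai15}; see \cite[Lemma 8.7]{HL26} for this form. There are finitely many $G\times G'$-orbits of pairs $(\Delta,\Delta')$, so the constants can be taken uniform.
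\end{proof}

This proves the second part of Theorem~\ref{thm:C} for connected limit sets.

\subsection{Quasiconformal universality: disconnected limit sets}
If the limit sets are Cantor sets, then $G$ and $G'$ are Schottky groups. They have subgroups of finite index of equal rank, and these are quasiconformally conjugate. So assume that there are nontrivial components. We match compression disks by Whyte's theorem, as in \cite[\S8.2]{HL26}.

Each face $\Delta$ contains a unique component $U$ of the ordinary set with $\partial\Delta\subset\partial U$. We say that $\Delta$ \emph{borders} $U$. If two faces have the same color, then the same colors occur around the components that they border.

Suppose that $U\ne\Delta$. Then $U$ covers the outer boundary of a component $V$ of the characteristic compression body \cite{Bon83}. This $V$ is obtained from $k\ge1$ thickened closed surfaces by attaching at least one $1$-handle. The lifts of the inner surfaces correspond to the faces that border $U$.

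By residual finiteness, $V$ has a finite regular cover in which every inner surface is covered with degree at least $m$, for any given $m$. A cover of degree $n$ of this kind has at most $kn/m$ inner surfaces and at least $n$ handles. By sliding handles we can attach them along any connected graph with that number of edges. So for large $m$ we can arrange that each inner surface is joined by a handle to a surface of each color that occurs around $U$. Lift the boundaries of the cocores to smooth Jordan curves in $U$, and parametrize them equivariantly. Do this for one $U$ in each orbit, and carry the curves to the other components by chosen group elements.

These curves cut $\cbar$ into a tree of regions $R_Z$, one for each nontrivial component $Z$. The region $R_Z$ is the complement of a family of disks in the faces of $Z$, which we call \emph{holes}. Across the boundary of a hole lies a region $R_{Z_1}$. Give the hole the color of the face of $Z_1$ that contains $Z$. In a face that borders $U$, the holes of each color occurring around $U$ form a nonempty family, which is cofinite under a cocompact group of isometries. Only finitely many such configurations occur, up to M\"obius maps. Make the same construction for $G'$.

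Let $\Phi$ be a map given by Proposition~\ref{prop:qc}, and let $\Delta$ be any face of $Z$. The holes of one color in $\Delta$ and in $\Phi(\Delta)$ form separated nets in hyperbolic planes. By \cite{Why99} there is a bijection between them at bounded distance from $\Phi$. The bound is uniform, since it comes from Hall's marriage theorem and the linear isoperimetric inequality.

We realize these bijections by a map. Shrink the holes to small disks, and push them slightly so that the images under $\Phi$ are uniformly separated from the target holes. Divide the holes into boundedly many families, each so sparse that its members can be moved to their targets within disjoint balls of bounded radius, fixing all the other disks and targets. Move one family at a time, and then undo the shrinking.

This changes $\Phi$ in each face, by a bounded distance, into a uniformly bi-Lipschitz map that sends each hole to its partner. We can also make it match the parametrizations of their boundaries, reversing one of them if the orientations require it. The new homeomorphism of $\cbar$ equals $\Phi$ on $Z$. So it is uniformly quasiconformal, by Rickman's lemma \cite{Ric69}. It maps $R_Z$ onto $R_{Z'}$ and preserves the colors of holes.

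We now move outward through the tree of regions. Suppose that a hole of $R_Z$ has been matched with a hole of $R_{Z'}$, and let $Z_1,Z'_1$ be the components across them. The faces $\Delta_1\supset Z$ and $\Delta'_1\supset Z'$ of these components have the same color. So Proposition~\ref{prop:qc} gives a map $\Phi_1$ with $\Phi_1(\Delta_1)=\Delta'_1$.

The holes of $R_{Z_1}$ and $R_{Z'_1}$ that contain $Z$ and $Z'$ also have the same color. After composing $\Phi_1$ with an element of the stabilizer of $\Delta'_1$, we may assume that it sends the first of them uniformly close to the second. Exchanging two partners, we may assume that the bijection of holes matches them. The map on $R_{Z_1}$ then agrees with the map on $R_Z$ along the common curve.

Inserting these maps one hole at a time gives a sequence of uniformly quasiconformal maps of $\cbar$, which is eventually constant on each region. A limit is quasiconformal and matches the nontrivial components bijectively. These are dense in both limit sets, so it maps $\La(G)$ onto $\La(G')$. This completes the proof of Theorem~\ref{thm:C}. \qed

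\subsection{Proofs of Theorems~\ref{thm:A} and \ref{thm:B}}
We first check that a hyperbolic group $G'$ lies in $\fG$ if its boundary is homeomorphic to that of a group as in Theorem~\ref{thm:B}. The splittings over finite subgroups and the JSJ splittings are determined by the topology of the boundary, also in the presence of torsion \cite{Bow98}. So $G'$ has a finite hierarchy over elementary subgroups that ends in elementary or virtually Fuchsian groups. It has conformal dimension at most one by \cite[Theorem 1.1]{CM22}, and it is virtually torsion-free by \cite{Wis21}. By (H1), all these boundaries are carpet-free.

Now let $G\in\fG$ have carpet-free boundary. If its rigid pieces are pairwise disjoint, then every homeomorphism from $\partial G$ to the boundary of a group in $\fG$ is balanced. Theorem~\ref{thm:C} gives a quasi-isometry, hence a quasisymmetry. For an ambient homeomorphism of limit sets it gives a quasiconformal map.

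Suppose instead that two rigid pieces $P_1,P_2$ meet at a point $p$. Take $G_m$ and $h_m$ from Corollary~\ref{cor:stretch}. Suppose that infinitely many $\partial G_m$ admit quasisymmetries $q_m$ to one boundary $\partial G'$. Since $q_m$ is balanced, the homeomorphisms $q_mh_m:\partial G\to\partial G'$ satisfy
\[
\alpha(q_mh_m,P_1,p)/\alpha(q_mh_m,P_2,p)=m^{\pm1}.
\]
But by \eqref{eq:exponent}, this ratio takes only finitely many values on homeomorphisms $\partial G\to\partial G'$. So the $\partial G_m$ fall into infinitely many quasisymmetry classes. If $G$ is Kleinian, they are limit sets ambiently homeomorphic to $\La(G)$.

This proves Theorem~\ref{thm:B}, and Theorem~\ref{thm:A} for carpet-free limit sets. The sphere is universal in both senses, since no proper subset of $\cbar$ is homeomorphic to it. The remaining limit sets are covered by Proposition~\ref{prop:carpet}. \qed

\begin{thebibliography}{LMM26}

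\bibitem[BF92]{BF92} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992).

\bibitem[BKM09]{BKM09} M.~Bonk, B.~Kleiner and S.~Merenkov, \emph{Rigidity of Schottky sets}, Amer. J. Math. 131 (2009).

\bibitem[BN08]{BN08} J.~Behrstock and W.~Neumann, \emph{Quasi-isometric classification of graph manifold groups}, Duke Math. J. 141 (2008).

\bibitem[Bon83]{Bon83} F.~Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[Bow98]{Bow98} B.~Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem[BW13]{BW13} H.~Bigdely and D.~Wise, \emph{Quasiconvexity and relatively hyperbolic groups that split}, Michigan Math. J. 62 (2013).

\bibitem[CM11]{CM11} C.~Cashen and N.~Macura, \emph{Line patterns in free groups}, Geom. Topol. 15 (2011).

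\bibitem[CM17]{CM17} C.~Cashen and A.~Martin, \emph{Quasi-isometries between groups with two-ended splittings}, Math. Proc. Cambridge Philos. Soc. 162 (2017).

\bibitem[CM22]{CM22} M.~Carrasco and J.~Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, Invent. Math. 227 (2022).

\bibitem[DD89]{DD89} W.~Dicks and M.~Dunwoody, \emph{Groups acting on graphs}, Cambridge Univ. Press, 1989.

\bibitem[DE86]{DE86} A.~Douady and C.~Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem[Ha\"i15]{Hai15} P.~Ha\"issinsky, \emph{Hyperbolic groups with planar boundaries}, Invent. Math. 201 (2015).

\bibitem[HL26]{HL26} P.~Ha\"issinsky and Y.~Luo, \emph{Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups}, arXiv:2608.12287.

\bibitem[Kap01]{Kap01} I.~Kapovich, \emph{The combination theorem and quasiconvexity}, Internat. J. Algebra Comput. 11 (2001).

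\bibitem[KK00]{KK00} M.~Kapovich and B.~Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem[LMM26]{LMM26} Y.~Luo, M.~Mj and S.~Mukherjee, \emph{Universality of the Basilica}, arXiv:2601.13553.

\bibitem[LT17]{LT17} L.~Louder and N.~Touikan, \emph{Strong accessibility for finitely presented groups}, Geom. Topol. 21 (2017).

\bibitem[Mac10]{Mac10} J.~Mackay, \emph{Spaces and groups with conformal dimension greater than one}, Duke Math. J. 153 (2010).

\bibitem[Mor84]{Mor84} J.~Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in The Smith conjecture, Academic Press, 1984.

\bibitem[Mye82]{Mye82} R.~Myers, \emph{Simple knots in compact, orientable 3-manifolds}, Trans. Amer. Math. Soc. 273 (1982).

\bibitem[Pau96]{Pau96} F.~Paulin, \emph{Un groupe hyperbolique est d\'etermin\'e par son bord}, J. London Math. Soc. 54 (1996).

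\bibitem[PW02]{PW02} P.~Papasoglu and K.~Whyte, \emph{Quasi-isometries between groups with infinitely many ends}, Comment. Math. Helv. 77 (2002).

\bibitem[Ric69]{Ric69} S.~Rickman, \emph{Removability theorems for quasiconformal mappings}, Ann. Acad. Sci. Fenn. Ser. A I 449 (1969).

\bibitem[Swa96]{Swa96} G.~A.~Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).

\bibitem[Why58]{Why58} G.~T.~Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. 45 (1958).

\bibitem[Why99]{Why99} K.~Whyte, \emph{Amenability, bi-Lipschitz equivalence, and the von Neumann conjecture}, Duke Math. J. 99 (1999).

\bibitem[Wis21]{Wis21} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\end{thebibliography}

\end{document}
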